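\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\m}{\mathbf m}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Almost exponential mixing with zero entropy]
{Almost exponential mixing with zero entropy from Deterministic Walks in Random Sceneries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An exponentially mixing volume preserving diffeomorphism is Bernoulli, by a theorem of Dolgopyat, Kanigowski and Rodriguez Hertz, who asked whether this can fail for a stretched exponential rate. We let deterministic walks in random sceneries drive one another, and obtain a $C^\infty$ volume preserving flow of zero topological entropy which is mixing of all orders at rate $\exp(-t^{1-o(1)})$ on H\"older observables. Thus no stretched exponential rate implies even positive entropy.
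\end{abstract}

\maketitle

\section{Introduction}

Entropy and the rate of mixing are two ways to measure how chaotic a smooth system is. At the exponential scale they are tied together. Dolgopyat, Kanigowski and Rodriguez Hertz proved that a $C^{1+\alpha}$ diffeomorphism which is exponentially mixing for a smooth measure is Bernoulli, and so has positive entropy (\cite{DKR}). They asked whether the hypothesis is optimal, and in particular whether a diffeomorphism can mix at a rate $e^{-n^{a}}$, $0<a<1$, without being Bernoulli (Question 1.6 in the arXiv version).

The published examples that we know of mix much more slowly. Horocycle flows and some Kochergin flows have zero entropy and mix polynomially (\cite{R,F}). In \cite{DDKN} there are non-Bernoulli $K$-diffeomorphisms with any prescribed polynomial rate, in a dimension which grows with the rate. Zero entropy is also compatible with the central limit theorem (\cite{DDKN,DFK,GB}), and with mixing on the disc (\cite{WYZ}). To see the difficulty, note that the correlation of $f\circ F^n$ and $f$ at time $n$ is the variance of $f$. Hence a rate $e^{-n^a}$ for Lipschitz observables forces $\|DF^n\|\ge ce^{n^a}$, whereas the entropy has to stay zero.

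In this paper we answer the question in the $C^\infty$ category, for all $a<1$ at once, and with zero topological entropy. Put
$$\omega(t)=t\exp\big(-(\log t)^{3/4}\big),\qquad t\ge2 .$$
This function is increasing and eventually exceeds $t^a$ for every $a<1$. We construct a $C^\infty$ flow $\varphi_t$ on a closed connected manifold $M$, preserving a smooth probability volume $\m$, which has zero topological entropy and satisfies
\begin{equation}\label{main}
\Big|\int\prod_{i=0}^n f_i\circ\varphi_{t_i}\,d\m-\prod_{i=0}^n\int f_i\,d\m\Big|
\le C_{n,\beta}\,e^{-\omega(g)}\prod_{i=0}^n\|f_i\|_{C^\beta}
\end{equation}
for all $n\ge1$, $0<\beta<1$ and $g=\min_{i\ne j}|t_i-t_j|\ge2$ (Theorems \ref{entropy} and \ref{mixing}). Its time-one map is the required diffeomorphism.

Our starting point is the model of Dou and Park (\cite{DP}), a relative of the $T,T^{-1}$ transformation (\cite{Ka}). There an irrational rotation moves a Bernoulli scenery forward and backward. The range of the walk is sublinear, so the entropy vanishes, and the return times of the rotation tune the range to give any intermediate complexity. We use walks of range $L_k=T_k^{1-o(1)}$ and duration $T_k$, in sceneries which are geodesic flows. Two obstacles arise. The walks have to be smooth. Also the base of a skew product is a factor, which prevents fast mixing.

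For the first obstacle, we observe that at the far end of an excursion a perturbation of size $e^{-2L_k}$ along a horocycle has an effect of size one after the walk has come back. So each walk can drive a longer one at a negligible cost in the $C^\infty$ topology. For the second, we replace the rotation by a horocycle flow which commutes with the sceneries. The same space can then serve as a base at one stage and as a scenery at the next, and the two halves of $M$ exchange these roles forever.

The flow is a limit of conjugates, as in the method of Anosov and Katok (\cite{AK}). Tiny perturbations placed between a long expansion and a long contraction were used for smooth cocycles by Wang and You (\cite{WY}). Obtaining mixing from random choices goes back to Ornstein (\cite{O}). The closest construction we know is that of Wang, Yu and Zhou (\cite{WYZ}), who conjugate a fixed rotation by random products which change by one factor at a time. The derivatives of their maps grow too slowly for a stretched exponential rate.

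In section 2 we fix the scales and describe the sceneries. In section 3 we discuss recurrence of the horocycle flow and choose the places where the walks run. In section 4 we construct the flow and show that its topological entropy is zero, and in section 5 we prove \eqref{main}.

\section{Preliminaries}

\subsection{Scales and sizes}
Put
$$T_k=2^{k^3},\qquad L_k=2^{-k^2}T_k,\qquad \ell_k=L_{k-1}/k .$$
As $k\to\infty$,
\begin{equation}\label{scales}
\log T_{k+1}+L_{k-2}+\frac{L_kT_{k-1}}{T_k}=o(\ell_k),\qquad kT_{k-1}=o(L_k).
\end{equation}
The index $k$ is always assumed to be large. Constants $C,c>0$ may change from line to line. They do not depend on $k$ or on the random choices made below.

For a sequence of smooth objects $f_k$ we write $f_k\prec A_k$ if for every $r$ there is $C_r$ with $\|f_k\|_{C^r}\le\exp(C_rA_k)$. Here $A_k\ge1$. Matrices are measured by their entries, and for a diffeomorphism the bound is required for the inverse too. The relation is preserved by differentiation, and by a bounded number of sums, products, compositions and push-forwards.

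\subsection{The sceneries}
Let $G=SL(2,\R)$ and
$$u_+(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\quad u_-(t)=\begin{pmatrix}1&0\\t&1\end{pmatrix},\quad a(t)=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix}.$$
The generators $U_\pm$ of $u_\pm$ satisfy ${\rm Ad}(a(t))U_\pm=e^{\pm2t}U_\pm$.

Fix an irreducible cocompact lattice $\Gamma<PSL(2,\R)^4$ and let $Y=PSL(2,\R)^4/\Gamma$. It carries four commuting volume preserving actions of $G$, denoted by $G_0,G_1,G_2,G_3$. An element $g$ acts with $C^r$ norm at most $C_r\|g\|^{C_r}$. Let $h_s$ be the action of $u_+(s)\in G_0$, and let $d_T$ be that of $a(\frac12\log T)\in G_0$. Thus $d_Th_sd_T^{-1}=h_{Ts}$. On a power of $Y$ these actions are taken diagonally.

Let $Z=Y\times Y$. We call the first coordinate of a point of $Z$ its {\it clock} and the second its {\it label}. We use two known facts.

\begin{proposition}\label{facts}
\begin{enumerate}
\item Let $\xi=\kappa\,a(\ell)\,\kappa'$, where $\kappa,\kappa'$ are independent and uniformly distributed in $SO(2)$, and let $\xi$ act on $Z$ through one of the $G_e$. Then the operator $f\mapsto\E f(\xi\,\cdot)$ has norm at most $Ce^{-c\ell}$ on the functions of mean zero in $L^2(Z)$.
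\item The flow $h_s$ is minimal on $Y$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1). By the strong spectral gap (\cite{KS}), there is $p<\infty$ such that the representation of each $G_e$ on $L^2_0(Y)$ has matrix coefficients in $L^p(G)$ for a dense set of vectors. This passes to $L^2_0(Z)=(L^2_0\otimes L^2)\oplus L^2_0$, so some tensor power of the latter representation is tempered. By \cite{CHH}, its $SO(2)$-invariant unit vectors satisfy $|\langle a(\ell)v,w\rangle|\le Ce^{-c\ell}$, which is the assertion.

(2). This is classical, see \cite{B}. We recall the reason. We have $h_{[0,T]}y=d_Th_{[0,1]}d_T^{-1}y$. Thicken the unit segment slightly along the lower triangular subgroup of $G_0$ and along $G_1\times G_2\times G_3$. These directions are not expanded by $d_T$, and the thickened segment contains a ball of fixed radius. As $d_T$ is mixing and $Y$ is compact, its image meets any given ball for all large $T$.
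\end{proof}

Our manifold is
$$M=M_0\times M_1,\qquad M_0=M_1=Z^3,$$
of dimension $144$. We write $M_k$ for $M_{k \bmod 2}$, and $\m$ for the normalized volume on each of these spaces. Let $X$ be the generator of $h_s$ on $M$. A {\it factor} is one of the six copies of $Z$. A {\it channel} is a factor together with a {\it colour} $e\in\{1,2,3\}$; it gives an action of $G$ on $M$, namely $G_e$ on that factor. The eighteen channels commute with each other and with $h_s$. Colours, and the numbers of the three factors of $M_k$, are read modulo $3$.

\subsection{Shears and words}
Fix a channel, and let $\gamma:M\to G$ be smooth and independent of its factor. The {\it shear} $S(p)=\gamma(p)p$ is a volume preserving diffeomorphism. Since the channel commutes with $h_s$,
\begin{equation}\label{shear}
S_*X=X+(X\gamma)\gamma^{-1},
\end{equation}
where elements of the Lie algebra are read as vector fields of the channel. If $\gamma\prec A_k$, then $S\prec A_k$. The same holds for a shear in several channels, if $\gamma$ is independent of all their factors.

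For $w\in\R^5$ we define the {\it word}
$$[w]=u_+(w_5)\,u_-(w_4)\,u_+(w_3)\,u_-(w_2)\,u_+(w_1).$$
Its inverse is $[w^*]$, where $w^*=-(w_5,\dots,w_1)$.

\begin{lemma}\label{words}
\begin{enumerate}
\item There is a measurable map $w:G\to\R^5$ with $[w(g)]=g$ and $|w(g)|\le C\|g\|^2$.
\item If $b=1$ or $\Delta=0$, then $[(0,-be^{\Delta},e^{-\Delta}-1,b,e^{\Delta}-1)]=a(\Delta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a suitable sign, $g'=u_-(\pm1)g$ has $|g'_{21}|=|g_{11}|+|g_{21}|\ge\|g\|^{-1}$, and
$$g'=u_+\Big(\frac{g'_{11}-1}{g'_{21}}\Big)\,u_-(g'_{21})\,u_+\Big(\frac{g'_{22}-1}{g'_{21}}\Big).$$
This gives (1), and (2) is a direct multiplication.
\end{proof}

\section{Some recurrence properties of $(Y,h_s)$}

A walk in one factor must be timed by other factors, and different walks must not run at the same time. The following proposition provides such a timetable for three clocks.

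\begin{proposition}\label{boxes}
There is $C_0>1$ with the following property. For $j=1,2,3$, in the product $Y\times Y$ of the two coordinates of $Y^3$ other than the $j$-th, there are hypersurfaces $\Theta_j^0\subset{\rm int}\,\Theta_j$, both products of closed discs, such that
\begin{enumerate}
\item $(s,z)\mapsto h_sz$ is an embedding of $[0,1]\times\Theta_j$;
\item the three images, regarded as subsets of $Y^3$, are pairwise disjoint;
\item every orbit segment of length $C_0$ in $Y\times Y$ meets $\Theta_j^0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $n_1=1$. Suppose that $n_i$ is chosen. As there are no periodic orbits, there is a closed transversal disc $\Sigma_i\subset Y$ such that $(s,z)\mapsto h_sz$ embeds $[0,20n_i]\times\Sigma_i$. Let $\Sigma_i^0$ be a smaller concentric disc. By minimality and compactness there is $n_{i+1}\ge n_i$ such that every orbit segment of length $n_{i+1}$ meets $\Sigma_i^0$.

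If $\{i,i',j\}=\{1,2,3\}$ and $i<i'$, set
\begin{align*}
\Theta_j&=h_{5jn_i}\Sigma_i\times h_{[5jn_{i'},\,(5j+3)n_{i'}]}\Sigma_{i'},\\
\Theta_j^0&=h_{5jn_i}\Sigma^0_i\times h_{[(5j+1)n_{i'},\,(5j+2)n_{i'}]}\Sigma^0_{i'}.
\end{align*}
Then (1) is clear. On the $j$-th image, each coordinate $l\ne j$ lies in $h_{[5jn_l,(5j+4)n_l]}\Sigma_l$. Any two images restrict a common coordinate, and restrict it to disjoint sets. This gives (2). Finally, within a bounded time the coordinate $i'$ enters the second set in the definition of $\Theta^0_j$ and stays there for a time $n_{i'}\ge n_{i+1}$. During that time the coordinate $i$ crosses $h_{5jn_i}\Sigma_i^0$. This gives (3).
\end{proof}

The next lemma says that motion in the channels cannot cancel motion along $h_s$, except on a small set.

\begin{lemma}\label{returns}
Let $\gamma\in G_1\times G_2\times G_3$, $S\ge1$ and $\varepsilon>0$. Then
$$\m\{y\in Y: d(y,h_\tau\gamma y)\le\varepsilon\text{ for some }\tau\in[1,S]\}\le CS^3\varepsilon ,$$
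where $C$ does not depend on $\gamma$.
\end{lemma}
\begin{proof}
Cover $[1,S]$ by $O(S)$ intervals of a small fixed length $c$. Let $E$ be the set obtained by restricting $\tau$ to one of them, and let $v_r=u_-(r)\in G_0$. Suppose that $y$ and $v_ry$ belong to $E$, with times $\tau$ and $\tau'$, and that $|r|\le cS^{-2}$. The element
$$b=u_+(\tau')u_-(r)u_+(-\tau)=\begin{pmatrix}1+\tau'r&\tau'-\tau-\tau\tau'r\\ r&1-\tau r\end{pmatrix}\in G_0$$
is within $O(c)$ of the identity, and $h_{\tau'}\gamma v_ry=b\,h_\tau\gamma y$. Hence $d(v_ry,by)\le C\varepsilon$. The upper left entries of $v_r$ and $b$ differ by at least $|r|$. If $c$ is small compared with the injectivity radius, it follows that $|r|\le C\varepsilon$. So $E$ meets each $v$-orbit segment of length $cS^{-2}$ in a set of length at most $C\varepsilon$. Since $v_r$ preserves $\m$, we get $\m(E)\le CS^2\varepsilon$.
\end{proof}

We now rescale Proposition \ref{boxes}. The {\it station} $S_{k,j}$ is the set of $p\in M$ for which the two clocks of $M_k$ other than the $j$-th have the form
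$$h_sd_{T_k}z,\qquad z\in\Theta_j,\quad 0\le s\le T_k .$$
We call $s$ the {\it height} and $z$ the {\it entry point}. The three stations of level $k$ are disjoint. Every orbit segment of length $C_0T_k$ enters $S_{k,j}$ at a point of $\Theta_j^0$, and successive entries into $S_{k,j}$ are more than $T_k$ apart.

Fix smooth functions $\chi_1,\dots,\chi_5:\Theta_j\to[0,1]$, supported in the interior of $\Theta_j$, such that
$$\chi_1=1\text{ on }\Theta_j^0,\qquad \chi_{q+1}=1\text{ on }\supp\chi_q .$$

Twelve channels are {\it allowed} in $S_{k,j}$: those of the $j$-th factor of $M_k$, and those of the factors of $M_{k+1}$. Divide the station by height into five equal {\it rounds}, and each round into sixty equal {\it slots}. In each round give five slots to each allowed channel, with the signs $+,-,+,-,+$ in order of height. For a slot $Q$ with sign $\pm$, let $U_Q$ be the vector field $U_\pm$ of its channel. The {\it tip} of $Q$ is the part of $Q$ where $\chi_4(z)=1$ and the height lies in the middle fifth of its range. Whether a point lies in $Q$, or in its tip, does not depend on the factor of $Q$.

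A vector field is {\it admissible of level $k$} if it is a sum $\sum_Q\phi_QU_Q$ over the slots of level $k$, where $\phi_Q$ is smooth, supported in the tip of $Q$, and independent of the factor of $Q$. Its size is that of the functions $\phi_Q$.

Given a round and an allowed channel, we fix two smooth functions $\theta:\R\to[0,1]^5$ of the height, by rescaling functions which do not depend on $k$. In the {\it rising schedule}, $\theta_q$ passes from $0$ to $1$ inside the middle fifth of the $q$-th slot of the channel. In the {\it falling schedule}, $\theta_q$ passes from $1$ to $0$ inside the middle fifth of its $(6-q)$-th slot. Write $\theta w=(\theta_qw_q)_q$. In both cases, while $\theta_q$ varies the entries before it are constant and those after it are zero. Hence if $Xw=0$, then
\begin{equation}\label{schedule}
(X[\theta w])[\theta w]^{-1}=\sum_{q=1}^5\theta_q'\,w_q\,U_{Q_q},
\end{equation}
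where $Q_q$ is the slot in which $\theta_q$ varies. The left side is unchanged if $[\theta w]$ is multiplied on the right by a function which is constant along the flow.

\section{Topological entropy}

At each level we construct two diffeomorphisms. The first, $W_k$, makes a deterministic excursion of range $L_k$ in every slot of level $k$. The second, $N_k$, moves $M_k$ by random elements which are determined by the position in $M_{k-1}$. Both change along the flow only in the tips of level $k-1$.

To every channel $\mathfrak c$ we assign a station $S_{k-1,j(\mathfrak c)}$ in which it is allowed. If its factor is the $j$-th factor of $M_{k-1}$, we put $j(\mathfrak c)=j$. If its factor lies in $M_k$ and its colour is $e$, we put $j(\mathfrak c)=e+1$.

\begin{proposition}\label{walk}
There is a volume preserving diffeomorphism $W_k\prec L_k$ which is the identity outside the slots of level $k$, and on each slot is a shear in the channel of that slot, depending on clocks only. Moreover:
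\begin{enumerate}
\item $(W_k)_*E=e^{-2L_k}E$ for every admissible field $E$ of level $k$.
\item If the $M_k$-coordinate of $p$ is fixed, then the $M_{k-1}$-coordinate of $W_kp$ is a volume preserving function of the $M_{k-1}$-coordinate of $p$.
\item $(W_k)_*X-X$ is admissible of level $k-1$, with size $\prec\ell_k$. Its terms in a channel $\mathfrak c$ are supported in the second round of $S_{k-1,j(\mathfrak c)}$, over $\supp\chi_2$.
\item $W_kh_{T_{k-1}}W_k^{-1}\prec\ell_k$.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix smooth functions $\psi^\uparrow,\psi^\downarrow,\psi:[0,1]\to[0,1]$. The first two are supported in $(0.1,0.3)$ and $(0.7,0.9)$ respectively, and each equals $1$ on some interval. The third equals $1$ on their supports and is supported in $(0.05,0.35)\cup(0.65,0.95)$.

Let $Q$ be a slot of level $k$, with channel $\mathfrak c$ and sign $\pm$. Normalize its range of heights to $[0,1]$. Consider an orbit segment which crosses $Q$, with entry point $z$. Let $v_1<v_2<\cdots$ be the normalized heights at which it enters $S_{k-1,j(\mathfrak c)}$, and let $z_1,z_2,\dots$ be the corresponding entry points. Put
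$$A^\uparrow=\sum_n\psi^\uparrow(v_n)\chi_1(z_n),\qquad A^\downarrow=\sum_n\psi^\downarrow(v_n)\chi_1(z_n).$$
Both sums are at least $cT_k/T_{k-1}$. Define
$$\Delta_n=\mp L_k\,\chi_4(z)\,\chi_1(z_n)\Big(\frac{\psi^\uparrow(v_n)}{A^\uparrow}-\frac{\psi^\downarrow(v_n)}{A^\downarrow}\Big),\qquad b_n=\chi_5(z)\psi(v_n)\chi_2(z_n).$$
Then $b_n=1$ whenever $\Delta_n\ne0$. Let $w^n$ be the vector of Lemma \ref{words}(2) for $\Delta_n$ and $b_n$. Thus $[w^n]=a(\Delta_n)$, and $w^n=0$ if $b_n=0$. From the $n$-th entry until the next one, set
\begin{equation}\label{gamma}
\gamma_Q=[\theta w^n]\;a(\Delta_1+\dots+\Delta_{n-1}).
\end{equation}
Here $\theta$ is the rising schedule of $\mathfrak c$ in the second round of $S_{k-1,j(\mathfrak c)}$, evaluated at the time elapsed since the $n$-th entry. Before the first entry, and outside $Q$, set $\gamma_Q=1$.

An entry can appear or disappear under a small change of the segment only where $w^n$ vanishes identically. Also $\sum_n\Delta_n=0$. Hence $\gamma_Q$ is smooth on $M$. Since $T_{k-1}=o(T_k)$, it equals $1$ at normalized heights outside $(0.04,0.96)$, and it equals $a(\mp L_k)$ on the tip of $Q$. It depends on two clocks of $M_k$ and two clocks of $M_{k-1}$, none of which belongs to the factor of $\mathfrak c$.

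The derivatives of order $r$ of $v_n,z_n,\Delta_n,b_n$ are at most $T_k^{C_r}$, because $h_s$ and $d_T$ have derivatives of polynomial size. By \eqref{scales}, $|\Delta_n|\le CL_kT_{k-1}/T_k\le\ell_k$. So $w^n\prec\ell_k$. As $\sum_n|\Delta_n|\le2L_k$, we also have $\gamma_Q\prec L_k$.

The shear defined by $\gamma_Q$ is supported in $Q$ and preserves $Q$. Let $W_k$ be the product of these shears, whose supports are disjoint.

Statement (1) holds because ${\rm Ad}(a(\mp L_k))U_\pm=e^{-2L_k}U_\pm$ and $\phi_Q$ is independent of the factor which is moved. For (2), the $M_k$-coordinate determines the slot, and the map in question is then either the identity or a shear of $M_{k-1}$. Statement (3) follows from \eqref{shear}, \eqref{schedule} and \eqref{gamma}.

For (4), put $t=T_{k-1}$. An orbit segment of length $t$ which meets the support of the shear of $Q$ lies in $Q$. So near any point, $W_kh_tW_k^{-1}$ is either $h_t$ or the composition of $h_t$ with the shear defined by $(\gamma_Q\circ h_t)\gamma_Q^{-1}$. By \eqref{gamma} this function is locally a product of at most four words of size $\prec\ell_k$.
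\end{proof}

We turn to the random maps. Put $\varepsilon=e^{-\ell_k}$. Using small cubes in finitely many charts, choose disjoint open {\it cells} $D\subset Y$ of diameter at most $\varepsilon$, and smooth functions $\eta_D:Y\to[0,1]$ supported in $D$, such that
$$\eta_D\prec\ell_k,\qquad \sum_D\m\{\eta_D=1\}\ge1-C\varepsilon .$$
For each factor $i$ of $M_k$, each colour $e$ and each cell $D$, let $\xi_{i,e,D}$ be a random element as in Proposition \ref{facts}(1), with $\ell=\ell_k$. All these elements, for all $k$, are independent. Those with a given $k$ form the {\it noise of level $k$}. We fix a small constant $c_0\in(0,1/2)$ and write
$$\delta_k=e^{-c_0\ell_k}.$$

Let $\mathcal C_e\subset M_{k-1}$ be the set of points of $S_{k-1,e}$ with entry point in $\Theta_e^0$ and height $\frac45T_{k-1}$. It lies between the fourth and fifth rounds. For $x\in M_{k-1}$ let $\sigma_e(x)\in[0,C_0T_{k-1}]$ be the time since the last visit of the orbit of $x$ to $\mathcal C_e$. Let $\lambda_{e+1}(x)$ be the label of the factor $e+1$ of $x$. Define
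\begin{equation}\label{J}
J_k(x)=\{(e,D):\ h_{-\sigma_e(x)}\lambda_{e+1}(x)\in D\}.
\end{equation}
This set contains at most one pair of each colour. Since $\sigma_e$ depends on clocks only, Fubini's theorem gives
\begin{equation}\label{cell}
\m\{x:(e,D)\in J_k(x)\}=\m(D)\le\delta_k .
\end{equation}

\begin{proposition}\label{noise}
There is a random shear $N_k(x,y)=(x,\nu(x)y)$ of $M_{k-1}\times M_k$, in the nine channels of $M_k$, with $N_k\prec\ell_k$ and the following properties.
\begin{enumerate}
\item $(N_kW_k)_*X-X$ is admissible of level $k-1$, with size $\prec\ell_k$.
\item $\nu(x)$ depends only on the $\xi_{i,e,D}$ with $(e,D)\in J_k(x)$.
\item For $x$ outside a nonrandom set of measure at most $\delta_k$, the operator $f\mapsto\E f(\nu(x)\,\cdot)$ has norm at most $\delta_k$ on $L^2_0(M_k)$.
\end{enumerate}
\end{proposition}
\begin{proof}
We define the component $\nu_{i,e}$ in two steps.

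{\it Step 1: renewing the value.} Let $\eta:\Theta_e\to[0,1]$ be a smooth function, with $\eta\prec\ell_k$, which vanishes within distance $\varepsilon$ of $\partial\Theta_e^0$ and equals $1$ beyond distance $2\varepsilon$. For $x\notin\mathcal C_e$, consider the closed orbit segment from the last visit to $\mathcal C_e$ to the next one. Let $\beta_e(x)$ be the product of the values $\eta(z)$ over all points of this segment which lie in $S_{k-1,e}$ at height $\frac45T_{k-1}$, where $z$ denotes the entry point. There are at most $C_0+1$ such points.

If one of these $z$ is at distance less than $\varepsilon$ from $\partial\Theta^0_e$, then $\beta_e$ vanishes near $x$. Otherwise both ends of the segment persist under a small change of $x$, so $\sigma_e$ and $\beta_e$ are smooth near $x$. Hence
$$w_{i,e}(x)=\beta_e(x)\sum_D\eta_D\big(h_{-\sigma_e(x)}\lambda_{e+1}(x)\big)\,w(\xi_{i,e,D})$$
is smooth outside $\mathcal C_e$, with $w_{i,e}\prec\ell_k$ and $Xw_{i,e}=0$ there. Undoing the volume preserving map $d_{T_{k-1}}$ shows that $\m\{\beta_e\ne1\}\le C\varepsilon$.

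On the part of $S_{k-1,e}$ over $\Theta^0_e$, let $\theta$ be the falling schedule of the channel $(i,e)$ in the fourth round, and its rising schedule in the fifth round. Everywhere else let $\theta=(1,\dots,1)$. Put
$$\nu^0_{i,e}=[\theta w_{i,e}].$$
Near the discontinuities of $\theta$ and near $\partial\mathcal C_e$ we have $\beta_e=0$. Near the rest of $\mathcal C_e$ we have $\theta=0$. So $\nu^0_{i,e}$ is smooth. It does not depend on the $e$-th factor of $M_{k-1}$.

{\it Step 2: making room for the walks.} Let $j\ne e$. The station $S_{k-1,j}$ is disjoint from $S_{k-1,e}$, so on it $\nu^0_{i,e}=[w_{i,e}]$ is constant along the flow. On $S_{k-1,j}$ we put
$$\nu_{i,e}=[\theta\,\chi_3(z)\,w_{i,e}^*]\;[w_{i,e}].$$
Here $z$ is the entry point for this station. The function $\theta$ is the rising schedule of $(i,e)$ in the first round, equals $(1,\dots,1)$ in the second, is the falling schedule in the third, and vanishes afterwards. Outside the two stations with $j\ne e$ we put $\nu_{i,e}=\nu^0_{i,e}$.

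This defines $N_k\prec\ell_k$, and (2) is clear. By \eqref{shear} and \eqref{schedule}, the field $(N_k)_*X-X$ is admissible of level $k-1$, with size $\prec\ell_k$.

To prove (1), write
$$(N_kW_k)_*X-X=(N_k)_*\big((W_k)_*X-X\big)+\big((N_k)_*X-X\big).$$
Let $\phi U$ be a term of $(W_k)_*X-X$, in a channel $\mathfrak c$, and put $j=j(\mathfrak c)$. By Proposition \ref{walk}(3) it is supported in the part of the second round of $S_{k-1,j}$ where $\chi_3=1$. On this set $\nu_{i,e}=1$ for $e\ne j$, and $\nu_{i,j}=\nu^0_{i,j}$. There are two cases.

If the factor of $\mathfrak c$ lies in $M_{k-1}$, it is the $j$-th factor, and $\nu$ does not depend on it on this set. If the factor lies in $M_k$, the colour of $\mathfrak c$ is different from $j$, so $\nu$ commutes with the channel on this set. In both cases
$$(N_k)_*(\phi U)=(\phi\circ N_k^{-1})\,U,$$
and $\phi\circ N_k^{-1}$ is independent of the factor of $\mathfrak c$. As $N_k$ preserves the tips of level $k-1$, this term is admissible, with size $\prec\ell_k$.

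For (3), note that at every $x$ there is a colour $e$ with $\nu_{i,e}(x)=[w_{i,e}(x)]$ for $i=1,2,3$. Indeed, in the first three rounds of $S_{k-1,j}$ we take $e=j$. In its last two rounds we take $e\ne j$. Outside the stations any colour will do.

Discard the $x$ at which, for some colour, $\beta_e\ne1$ or none of the cutoffs $\eta_D$ in $w_{i,e}$ equals $1$. They form a set of measure at most $C\varepsilon$. For the other $x$ we have $\nu_{i,e}(x)=\xi_{i,e,D}$, $i=1,2,3$, for some $e$ and $D$. These three elements are independent of each other and of the components of the other colours. The average over them is a tensor product of three operators from Proposition \ref{facts}(1), so it has norm at most $Ce^{-c\ell_k}$ on $L_0^2(Z^3)$. The average over the other colours is a contraction of $L^2_0(Z^3)$. This proves (3) if $c_0$ is small.
\end{proof}

Fix a large $k_0$. Put $H_{k_0-1}={\rm id}$ and, for $k\ge k_0$,
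$$B_k=H_{k-1}N_k,\qquad H_k=B_kW_k,\qquad X_k=(H_k)_*X .$$
Let $\varphi^k_t=H_kh_tH_k^{-1}$ be the flow of $X_k$. The norm of the operator $f\mapsto f\circ S$ on $C^r(M)$ is submultiplicative in $S$, and $\sum_{j\le k}(L_j+\ell_j)\le CL_k$. Hence
\begin{equation}\label{HB}
H_k\prec L_k,\qquad B_k\prec L_{k-1}.
\end{equation}

\begin{theorem}\label{entropy}
For every value of the noise, the fields $X_k$ converge in $C^\infty$ to a divergence free field $X_\infty$. Its flow $\varphi_t$ has zero topological entropy.
\end{theorem}
\begin{proof}
Let $E_k=(N_kW_k)_*X-X$. By Proposition \ref{noise}(1) and Proposition \ref{walk}(1), for $k>k_0$,
$$X_k-X_{k-1}=(B_{k-1}W_{k-1})_*E_k=e^{-2L_{k-1}}(B_{k-1})_*E_k .$$
By \eqref{HB} and \eqref{scales}, $(B_{k-1})_*E_k\prec\ell_k=L_{k-1}/k$. Hence the fields converge, and for every $r$
$$\|X_\infty-X_k\|_{C^r}\le e^{-L_k}$$
when $k$ is large, uniformly in the noise. The limit is divergence free because each $X_k$ is. Gronwall's inequality gives
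\begin{equation}\label{gronwall}
d_{C^1}(\varphi_t,\varphi_t^k)\le e^{Ct-L_k},\qquad t\ge1 .
\end{equation}

Take $t=T_{k-1}$. By \eqref{scales}, the right side of \eqref{gronwall} tends to zero. By Proposition \ref{walk}(4) and \eqref{HB},
$$\varphi_t^k=B_k\,(W_kh_tW_k^{-1})\,B_k^{-1}\prec L_{k-1}.$$
Therefore $\log\|D\varphi_{T_{k-1}}\|_\infty\le CL_{k-1}=o(T_{k-1})$. By submultiplicativity, $\frac1t\log\|D\varphi_t\|_\infty\to0$. The topological entropy is at most $\dim M$ times this limit.
\end{proof}

\section{Decay of correlations}

For $p\in M$ we write $J_k(p)$ for the set \eqref{J} at the $M_{k-1}$-coordinate of $p$. We say that $p$ and $p'$ {\it collide at level $k$} if $J_k(p)\cap J_k(p')\ne\emptyset$, and we let $I_k(p,p')$ be the indicator of this relation. Proposition \ref{noise}(2) has the following consequence.

\smallskip
($*$) {\it If $p$ collides at level $k$ with none of $p_1,\dots,p_n$, then $N_kp$ is independent of $(N_kp_1,\dots,N_kp_n)$.}
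\smallskip

We first show that two consecutive levels spread a point over the whole of $M$.

\begin{lemma}\label{spread}
\begin{enumerate}
\item If $|f|\le1$ and $\int f\,d\m=0$, then
$$\big\|\E\,(f\circ N_{k-1}W_{k-1}N_k)\big\|_{L^1}\le6\delta_{k-1}.$$
\item For every nonrandom measurable map $\Xi:M\to M$,
$$\E\int I_{k-1}(W_{k-1}N_kp,\ \Xi p)\,d\m(p)\le7\delta_{k-1}.$$
\end{enumerate}
\end{lemma}
\begin{proof}
Put $P_kf=\E(f\circ N_k)$, and let $\Pi_k$ denote integration over $M_k$.

(1). By Proposition \ref{noise}(3), $\|P_kf-\Pi_kf\|_{L^1}\le3\delta_k$ whenever $|f|\le1$. The function to be estimated is $P_k\big((P_{k-1}f)\circ W_{k-1}\big)$. So it is within $6\delta_{k-1}$ of $\Pi_k\big((\Pi_{k-1}f)\circ W_{k-1}\big)$ in $L^1$. Now $\Pi_{k-1}f$ is a function on $M_{k-2}=M_k$ with mean zero. By Proposition \ref{walk}(2) at level $k-1$, the last expression vanishes identically.

(2). Fix $x\in M_{k-1}$ outside the exceptional set of Proposition \ref{noise}(3), and fix a colour $e$. For the cells $D$ of level $k-1$ define
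\begin{align*}
A_D&=\{y\in M_k:(e,D)\in J_{k-1}(\Xi(x,y))\},\\
A'_D&=\{y\in M_k:(e,D)\in J_{k-1}(W_{k-1}(x,y))\}.
\end{align*}
Each of the two families consists of disjoint sets. By Proposition \ref{walk}(2) and \eqref{cell}, $\m(A'_D)\le\delta_{k-1}$. The contribution of this $x$ and this colour is
\begin{align*}
\sum_D\int_{A_D}\E\,1_{A'_D}(\nu(x)y)\,d\m(y)
&\le\sum_D\Big(\m(A_D)\m(A'_D)+\delta_k\sqrt{\m(A_D)\m(A'_D)}\Big)\\
&\le\delta_{k-1}+\delta_k .
\end{align*}
We sum over the three colours and add the measure of the exceptional set.
\end{proof}

Next we show that distant points of one orbit rarely collide. Put
$$\Psi^k_t=B_k^{-1}\varphi_tB_k .$$
This is the limit of the conjugates of $h_t$ by $W_kN_{k+1}W_{k+1}\cdots N_{k'}W_{k'}$ as $k'\to\infty$. The maps $W_j$ are not random, so $\Psi_t^k$ depends only on the noise of levels greater than $k$.

\begin{lemma}\label{separate}
For all $t\ge kT_{k-1}$,
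$$q_k(t):=\E\int I_k(p,\Psi_t^kp)\,d\m(p)\le C\delta_k .$$
\end{lemma}
\begin{proof}
Suppose first that $t<(k+1)T_k$. Let $\varepsilon=e^{-\ell_k}$ and
$$\Phi=B_k^{-1}\varphi_t^{k+1}B_k=(W_kN_{k+1}W_{k+1})\,h_t\,(W_kN_{k+1}W_{k+1})^{-1}.$$
By \eqref{gronwall}, \eqref{HB} and \eqref{scales}, $\Phi$ and $\Psi_t^k$ are uniformly within $\varepsilon$ of each other.

Fix a colour $e$, and let $\lambda=\lambda_{e+1}$ be the corresponding label of $M_{k-1}$. The shears $W_k$ and $W_{k+1}$ are controlled by clocks, and $N_{k+1}$ is controlled by $M_k$. So none of them is controlled by $\lambda$. Hence
$$\lambda(\Phi p)=h_t\gamma\,\lambda(p),$$
where $\gamma\in G_1\times G_2\times G_3$ depends only on the coordinates of $p$ other than $\lambda$.

If $p$ and $\Psi_t^kp$ collide in the colour $e$, then $h_{-s}\lambda(p)$ and $h_{-s'}\lambda(\Psi^k_tp)$ lie in the same cell for some $s,s'\in[0,C_0T_{k-1}]$. It follows that
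$$d\big(\lambda(p),h_\tau\gamma\lambda(p)\big)\le T_k^C\varepsilon,\qquad \tau=t+s-s'\in[1,2(k+1)T_k].$$
By Lemma \ref{returns} and Fubini's theorem, this holds on a set of measure at most $T_k^C\varepsilon$. Summing over the colours and using \eqref{scales}, we get $q_k(t)\le\delta_k$.

Now let $t\ge(k+1)T_k$. Since $B_{k+1}=B_kW_kN_{k+1}$, a change of variables gives
$$q_k(t)=\E\int I_k\big(W_kN_{k+1}p,\ W_kN_{k+1}\Psi_t^{k+1}p\big)\,d\m(p).$$
Condition on the noise of levels greater than $k+1$. If $p$ and $\Psi_t^{k+1}p$ do not collide at level $k+1$, then by ($*$) we may replace the first $N_{k+1}$ by an independent copy. Lemma \ref{spread}(2), applied to this copy, yields
$$q_k(t)\le q_{k+1}(t)+7\delta_k .$$
We iterate until we reach the level $K$ with $KT_{K-1}\le t<(K+1)T_K$, where the first case applies. As $\sum_{j\ge k}\delta_j\le2\delta_k$, the lemma follows.
\end{proof}

\begin{proposition}\label{moment}
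Let $f_0,\dots,f_n$ be real measurable functions bounded by $1$, with $\int f_0\,d\m=0$. If $t_1,\dots,t_n\ge kT_{k-1}$, then
$$\E\Big(\int f_0\prod_{i=1}^nf_i\circ\varphi_{t_i}\,d\m\Big)^2\le Cn\,\delta_{k-1}.$$
\end{proposition}
\begin{proof}
Write $B_k=H_{k-2}\Lambda$ with $\Lambda=N_{k-1}W_{k-1}N_k$. Condition on the noise of all levels other than $k-1$ and $k$. This fixes the functions $g_i=f_i\circ H_{k-2}$ and the maps $\Psi^k_{t_i}$. The square in the statement equals
$$\iint g_0(\Lambda p)\prod_{i=1}^ng_i(\Lambda\Psi^k_{t_i}p)\cdot g_0(\Lambda\tilde p)\prod_{i=1}^ng_i(\Lambda\Psi^k_{t_i}\tilde p)\;d\m(p)\,d\m(\tilde p).$$
Let $p_1,\dots,p_{2n+1}$ denote the points $\Psi^k_{t_i}p$, $\tilde p$ and $\Psi^k_{t_i}\tilde p$. Let $N'_{k-1}$ and $N'_k$ be independent copies of $N_{k-1}$ and $N_k$. We will replace the factor $g_0(\Lambda p)$ by $g_0(N'_{k-1}W_{k-1}N'_kp)$, in two steps.

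By ($*$), replacing $N_k$ by $N_k'$ in this factor does not change the expectation of the integrand, unless $p$ collides at level $k$ with some $p_l$. By Lemma \ref{separate} and \eqref{cell}, the set of such pairs $(p,\tilde p)$ has expected measure at most $Cn\delta_k$.

Next, condition also on $N_k$ and $N_k'$. By ($*$) at level $k-1$, we may replace $N_{k-1}$ by $N'_{k-1}$ in the same factor, unless $W_{k-1}N'_kp$ collides at level $k-1$ with some $W_{k-1}N_kp_l$. Apply Lemma \ref{spread}(2) to $N'_k$, with $N_k$ and $\tilde p$ fixed. It shows that the exceptional pairs have expected measure at most $7(2n+1)\delta_{k-1}$.

After the two replacements, the first factor is independent of the others, and these are bounded by $1$. So the remaining expectation is at most $\|\E(g_0\circ N'_{k-1}W_{k-1}N'_k)\|_{L^1}$. This is at most $6\delta_{k-1}$ by Lemma \ref{spread}(1).
\end{proof}

\begin{theorem}\label{mixing}
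For almost every value of the noise, the flow $\varphi_t$ satisfies \eqref{main} for all $n\ge1$ and all $0<\beta<1$.
\end{theorem}
\begin{proof}
Fix $n$. The Lipschitz norm below includes the supremum norm. Let $R_k$ be the supremum of
\begin{equation}\label{decouple}
\Big|\int f_0\prod_{i=1}^nf_i\circ\varphi_{t_i}\,d\m-\int f_0\,d\m\int\prod_{i=1}^nf_i\circ\varphi_{t_i}\,d\m\Big|
\end{equation}
over all real functions of Lipschitz norm at most $1$ and all $t_1,\dots,t_n\in[kT_{k-1},T_k^k]$.

Put $\rho=\delta_{k-1}^{1/(300(n+1))}$. Partition $M$ into $O(\rho^{-144})$ sets of diameter at most $\rho$. Replace each $f_i$ by a function which is constant on these sets, and each $t_i$ by a point of a $\rho$-net of the interval. This changes \eqref{decouple} by $O(\rho)$. Now apply Proposition \ref{moment} to the indicators of the sets, with the mean subtracted from the first one. We obtain
$$\E R_k\le C\rho+C\,(T_k^k/\rho)^n\rho^{-144(n+1)}\delta_{k-1}^{1/2}\le C\rho ,$$
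where the constants may now depend on $n$. By Markov's inequality and the Borel--Cantelli lemma, almost surely, for every $n$, we have $R_k\le\rho^{1/2}$ for all large $k$. Fix a value of the noise with this property. From now on constants may depend on it.

Given a large $t$, choose $k$ with $kT_{k-1}\le t<(k+1)T_k$. Then $k\le C(\log t)^{1/3}$, and
$$\ell_{k-1}\ge2^{-Ck^2}t\ge t\exp\big(-C(\log t)^{2/3}\big).$$
So $\ell_{k-1}/\omega(t)\to\infty$. Also $t^{3^n}\le T_k^k$. Thus for every $A>0$ and $t\ge2$,
\begin{equation}\label{block}
\eqref{decouple}\le C_{n,A}\,e^{-A\omega(t)}\prod_{i=0}^n\|f_i\|_{\rm Lip}\qquad\text{if }t_1,\dots,t_n\in[t,t^{3^n}].
\end{equation}

We now prove, by induction on $n$, that for every $A$ the left side of \eqref{main} is at most $C_{n,A}e^{-A\omega(g)}\prod_i\|f_i\|_{\rm Lip}$. We may assume that $0=t_0<t_1<\dots<t_n$ and that all the norms equal $1$. Let $i<n$ be the largest index with $t_i^3\le t_{i+1}$; the index $0$ has this property. Put $t=t_{i+1}\ge g$. By the maximality of $i$, the times $t_{i+1},\dots,t_n$ lie in $[t,t^{3^{n-i}}]$. The function
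$$F=\prod_{j\le i}f_j\circ\varphi_{t_j}$$
has Lipschitz norm at most $Ce^{Ct^{1/3}}$. Apply \eqref{block} to $F,f_{i+1},\dots,f_n$, with $A+1$ in place of $A$. It splits the integral into the product of the integrals over $j\le i$ and over $j>i$, with an error at most
$$Ce^{Ct^{1/3}-(A+1)\omega(t)}\le C'e^{-A\omega(g)}.$$
The induction hypothesis applies to both integrals.

Finally, for $0<\varepsilon<1$, a function of $C^\beta$ norm $1$ is uniformly within $C\varepsilon^\beta$ of a function of Lipschitz norm at most $C/\varepsilon$. Taking $\varepsilon=e^{-\omega(g)/\beta}$ and $A=1+(n+1)/\beta$ gives \eqref{main}.
\end{proof}

\begin{remark}
\begin{enumerate}
\item By Theorems \ref{entropy} and \ref{mixing}, the $C^\infty$ volume preserving diffeomorphism $\varphi_1$ mixes H\"older observables at the rate $e^{-n^a}$ for every $a<1$, and has zero entropy for every invariant measure. In particular it is neither Bernoulli nor a $K$-system. By \cite{DKR}, the rate $e^{-cn}$ is impossible for such a map. So $a=1$ is the exact threshold, among the rates $e^{-cn^a}$, both for the Bernoulli property and for positive entropy.
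\item The construction does not reach every subexponential rate, for instance $e^{-n/\log n}$. It also uses cutoff functions and a large dimension, and leaves the real analytic and low dimensional cases open.
\end{enumerate}
\end{remark}

\end{document}
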